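\documentclass[12pt]{article}

\usepackage[margin=2.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Chromatic number of $G(n,r,s)$ graphs near the middle layer\\ and a nonlinear Spencer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the order of magnitude of the chromatic number of generalized Johnson and Kneser graphs near the middle layer. The graph $G(n,r,s)$ joins two $r$-subsets of $[n]$ when they share exactly $s$ elements. We prove that $\chi(G(n,r,s))\geq(\pi^{-2}-o(1))s^2$ as $s\to\infty$, uniformly in $n\geq 2r\geq 4s$. For $n-2r=O(s)$ and $s=O(\sqrt n)$ this matches the Hadamard coloring of Balogh, Cherkashin and Kiselev up to a constant factor. If moreover $s=\Theta(\sqrt n)$, it shows that the list chromatic number is $\Theta(n)$.

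Behind these bounds is a theorem of Borsuk--Ulam type for the discrete cube: for any $m$ odd $1$-Lipschitz functions on $\{-1,1\}^n$ there is a vertex at which all of them are at most $\frac{\pi}{2}\sqrt m$ in absolute value. For linear functions this is Spencer's theorem with constant $\pi$. The same argument gives the Beck--Fiala and Koml\'os bounds with constants $\pi$ and $2\pi$.
\end{abstract}

\section{Introduction}

This paper is about colorings of the generalized Johnson graphs $G(n,r,s)$, where $n>r>s\geq 0$. Their vertices are the $r$-element subsets of $[n]=\{1,\dots,n\}$, and two of them form an edge when they have exactly $s$ elements in common. Joining two sets whenever they have at most $s$ elements in common gives the generalized Kneser graph, which we denote by $G(n,r,\leq s)$. It contains $G(n,r,s)$, and for $s=0$ both are the usual Kneser graph. We write $\chi_f\leq\chi\leq\chi_L$ for the fractional, ordinary and list chromatic numbers.

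The subject begins with the theorem of Lov\'asz~\cite{Lov}.

\begin{theorem}\label{Lovasz}
If $n\geq 2r$, then $\chi(G(n,r,0))=n-2r+2$.
\end{theorem}

The sets that contain a fixed $s$-element set span a copy of $G(n-s,r-s,0)$. Hence for $n\geq 2r$ we have
\begin{equation}\label{linear}
\chi(G(n,r,s))\geq n-2r+s+2.
\end{equation}

For fixed $r$ and $s$ the order of $\chi(G(n,r,s))$ is known (see \cite{FF,Zak}). Koshelev~\cite{Kosh} recently found the order of $\chi_L(G(n,r,s))$ for fixed $s\geq1$ and $r\geq 2s+3$. Continuing the work of Bulankina and Kupavskii~\cite{BK}, he did the same for Kneser graphs with $r\leq(1/2-\varepsilon)n$. His paper also contains the following general bound.

\begin{theorem}\label{General}
Every graph $G$ on $N$ vertices satisfies $\chi_L(G)\leq\lceil\chi_f(G)(\ln N+1)\rceil$.
\end{theorem}

Near the middle layer $r=n/2$ even the ordinary chromatic number is poorly understood. As long as $n-2r$ and $s$ are $O(\sqrt n)$, the fractional chromatic number is bounded, so the size of independent sets says almost nothing. Bobu, Kupriyanov and Raigorodskii~\cite{BKR} bounded $\chi(G(2r,r,s))$ from above by a function exponential in $s$. Balogh, Cherkashin and Kiselev~\cite{BCK} used Hadamard matrices to make the bound quadratic. We state their result without optimizing the constant.

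\begin{theorem}\label{Hadamard}
Let $n\geq 2r$, $r>s\geq1$ and $h=n-2r+2s$. If $2h^2\leq n$, then $\chi(G(n,r,\leq s))\leq 4h^2$.
\end{theorem}

They also showed that quadratically many colors are needed if all color classes have a certain natural form. This part of their work rests on Spencer's discrepancy theorem~\cite{Sp}. For arbitrary colorings, inequality \eqref{linear} gives only $\chi(G(2r,r,s))\geq s+2$.

The same gap occurs for a closely related family of Cayley graphs.

\begin{definition}
Let $Q_n=\{-1,1\}^n$, with the Hamming distance $\dist$. For $n>s$ the graph $Q(n,s)$ has vertex set $Q_n$, and two vertices are adjacent if they agree in at most $s$ coordinates.
\end{definition}

For $s$ of order $\sqrt n$ these graphs appear in the work of Alon, Hassidim, Lubetzky, Stav and Weinstein~\cite{AHLSW}. Theorems \ref{Lovasz} and \ref{General} place their chromatic number between the orders $\sqrt n$ and $n$.

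A fixed point theorem combined with concentration of measure comes within a logarithmic factor of the quadratic bound. Yu and Yu~\cite{YY} recently applied an argument of this kind to a bipartite version of $G(2r-1,r,\leq s)$ and disproved the Alon--Krivelevich conjecture. We claim no novelty for bounds of order $s^2/\ln s$. The logarithm there is the same one that separates a random signing from Spencer's theorem.

We answer two questions. The first is whether the Hadamard coloring has the right order among all colorings. It does.

\begin{theorem}\label{MainCube}
Let $n>s\geq1$. Then
$$
\chi(Q(n,s))\geq\frac{(s+1)^2}{\pi^2}.
$$
Moreover, in every proper coloring of $Q(n,s)$, with any number of colors, the neighbors of some vertex receive at least $\frac{(s+1)^2}{2\pi^2}$ different colors. Both statements also hold for $G(n,r,\leq s)$ whenever $n\geq 2r$ and $r>s\geq 1$.
\end{theorem}

The first statement says that every partition of $Q_n$ into $m$ parts has a part of diameter at least $n-\pi\sqrt m$. Asymptotically, nothing is lost when only one intersection size is forbidden.

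\begin{theorem}\label{MainExact}
For every $\varepsilon>0$ there is $s_0$ such that for all $s\geq s_0$ and $n\geq 2r\geq 4s$
$$
\chi(G(n,r,s))\geq\left(\frac{1}{\pi^2}-\varepsilon\right)s^2.
$$
\end{theorem}

Together with Theorems \ref{General} and \ref{Hadamard} this determines the order of magnitude.

\begin{corollary}\label{Order}
Fix $C\geq1$. Uniformly for $2r\leq n\leq 2r+Cs$ and $1\leq s\leq\min\{r/2,\,C\sqrt n\}$ we have
$$
\chi(G(n,r,s))=\Theta(s^2).
$$
If in addition $s\geq\sqrt n/C$, then $\chi_L(G(n,r,s))=\Theta(n)$. The same holds for $G(n,r,\leq s)$.
\end{corollary}

We do not determine the order when $n-2r$ is much larger than $s$, or when $s$ is much larger than $\sqrt n$.

To handle arbitrary colorings one has to replace the linear forms in Spencer's theorem by distances to color classes. So the second question is whether that theorem needs linearity at all. Call a function $f\colon Q_n\to\R$ \emph{odd} if $f(-x)=-f(x)$, and \emph{$\lambda$-Lipschitz} if changing one coordinate changes its value by at most $\lambda$. These two properties turn out to be enough.

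\begin{theorem}\label{Nonlinear}
Let $f_1,\dots,f_m\colon Q_n\to\R$ be odd $1$-Lipschitz functions. Then there is $x\in Q_n$ such that
$$
|f_k(x)|\leq\frac{\pi}{2}\sqrt m\qquad\text{for all }k\in[m].
$$
More generally, if for each coordinate at most $d$ of the functions depend on it, then $\sqrt m$ can be replaced by $\sqrt d$.
\end{theorem}

The rows of a Hadamard matrix, divided by $2$, show that this is sharp up to a factor of $\pi$. In the linear case Theorem \ref{Nonlinear} says the following. If a matrix $A$ has entries in $[-1,1]$ and at most $d$ nonzero entries in each column, then $\|Ax\|_\infty\leq\pi\sqrt d$ for some $x\in Q_n$. This contains Spencer's theorem and the bound conjectured by Beck and Fiala~\cite{BF}. A few more lines give the bound conjectured by Koml\'os.

\begin{theorem}\label{Komlos}
For any vectors $v_1,\dots,v_n\in\R^m$ of Euclidean length at most $1$ there is $x\in Q_n$ with $\|x_1v_1+\dots+x_nv_n\|_\infty\leq 2\pi$.
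\end{theorem}

To our knowledge, a proof of the Koml\'os conjecture, and hence of the Beck--Fiala conjecture, was first announced in 2026 by Guo, Fang and Lu~\cite{GFL}, with constant $3\sqrt{2\pi}$. So in the linear case we claim only a different proof and the stated constants. The earlier proofs of these discrepancy bounds that we know of rely on linearity or convexity, and they do not apply to distance functions.

Section 2 introduces a family of matrices on the cube and states the auxiliary results, which are proved in Section 3. Section 4 contains the lower bounds on chromatic numbers. Section 5 contains the upper bounds, both for discrepancy and for chromatic numbers.

\section{Auxiliary results}

The passage from $Q(n,s)$ to $G(n,r,s)$ uses the two-family form of the Frankl--R\"odl theorem \cite[Theorem 1.4]{FR}.

\begin{theorem}\label{FranklRodl}
For every $\eta\in(0,1/4)$ there is $\delta>0$ with the following property. Let $\ell$ be an integer with $\eta N\leq\ell\leq(1/2-\eta)N$. Let $\cF$ and $\cG$ be families of subsets of an $N$-element set such that $|F\cap G|\neq\ell$ for all $F\in\cF$ and $G\in\cG$. Then $|\cF||\cG|\leq(4-\delta)^N$.
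\end{theorem}

The other tools concern matrices whose rows and columns are indexed by $Q_n$. We identify a function on $Q_n$ with the corresponding diagonal matrix. We write $\|M\|$ for the operator norm, $[M,M']=MM'-M'M$ for the commutator, and $\iu$ for the imaginary unit.

\begin{definition}
Let $(e_x)_{x\in Q_n}$ be the standard basis of $\mathbb{C}^{Q_n}$, and let $x^{(j)}$ be $x$ with the sign of the $j$-th coordinate changed. Define matrices $\Gamma_1,\dots,\Gamma_n$ by
$$
\Gamma_je_x=x_1x_2\cdots x_{j-1}\,e_{x^{(j)}}.
$$
Put $D_a=a_1\Gamma_1+\dots+a_n\Gamma_n$ for $a\in\R^n$, and put $\omega=\Gamma_1\Gamma_2\cdots\Gamma_n$.
\end{definition}

The matrices $\Gamma_j$ are real and symmetric, $\Gamma_j^2=I$, and $\Gamma_j\Gamma_l=-\Gamma_l\Gamma_j$ for $j\neq l$. We will use three consequences.
\begin{enumerate}
\item We have $D_a^2=(a_1^2+\dots+a_n^2)I$, and the entry $(D_a)_{xy}$ vanishes unless $\dist(x,y)=1$.
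\item We have $\omega e_x=\pm e_{-x}$, so $\omega$ anticommutes with every odd function.
\item If $n$ is even, then $\omega$ anticommutes with every $\Gamma_j$, and hence with every $D_a$.
\end{enumerate}

The sum of all $\Gamma_j$ is the matrix from Huang's proof of the sensitivity conjecture~\cite{Huang}. We need the whole family $D_a$, where $a$ runs over the unit sphere $S^{n-1}$. The first lemma collects commutator estimates. Its second part is a form of Bernstein's inequality.

\begin{lemma}\label{Comm}
Let $g\colon Q_n\to\R$. For a matrix $M$, let $M^g$ be the matrix with entries $M_{xy}\sin(g(y)-g(x))$.
\begin{enumerate}
\item We have $\|M^g\|\leq\|M\|$, $\|M^g\|\leq\|[M,g]\|$ and $\|[M,\sin g]\|\leq\|[M,g]\|$.
\item If $g$ is $\lambda$-Lipschitz and depends only on the coordinates in $J$, then $\|[D_a,g]\|^2\leq\lambda^2\sum_{j\in J}a_j^2$.
\item If $g(x)=\sum_jc_jx_j$, then $\|[D_a,g]\|^2=4\sum_ja_j^2c_j^2$.
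\end{enumerate}
\end{lemma}

The second lemma is the topological input. It expresses the classical fact that the family $D_a$ is homotopically nontrivial (see \cite{ABS}). We include a direct proof that needs only Stokes' theorem.

\begin{definition}
Let $n\geq2$ be even, let $p\geq1$, and put $\Omega=\omega\otimes I_p$. A smooth map $L$ from a manifold to the complex $2^np\times2^np$ matrices is \emph{admissible} if each of its values is invertible and anticommutes with $\Omega$. The \emph{winding number} of an admissible map on $S^{n-1}$ is
$$
W(L)=\int_{S^{n-1}}\tr\left(\Omega\,(L^{-1}dL)^{n-1}\right).
$$
Here matrices of differential forms are multiplied using the exterior product.
\end{definition}

A constant map has winding number zero.

\begin{lemma}\label{Winding}
Let $n\geq2$ be even.
\begin{enumerate}
\item If $L$ is admissible on $S^{n-1}\times[0,1]$, then $W(L(\cdot,0))=W(L(\cdot,1))$.
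\item If $\gamma$ is an invertible $p\times p$ matrix, then the map $a\mapsto D_a\otimes\gamma$ is admissible on $S^{n-1}$ and its winding number is not zero.
\end{enumerate}
\end{lemma}

All our new results follow from the next lemma. For a function $\theta$ on $Q_n$, let $N(\theta)$ be the set of vertices at distance at most $1$ from some vertex where $\theta\neq0$.

\begin{lemma}\label{Key}
Let $n\geq2$ be even, and let $\theta_1,\dots,\theta_m\colon Q_n\to[-\pi/2,\pi/2]$ be odd functions. Suppose that
\begin{equation}\label{hyp}
\sum_{k\colon x\in N(\theta_k)}\|[D_a,\theta_k]\|^2<1\qquad\text{for all }a\in S^{n-1}\text{ and }x\in Q_n.
\end{equation}
Then there is $x\in Q_n$ such that $|\theta_k(x)|<\pi/2$ for all $k\in[m]$.
\end{lemma}

The idea of its proof comes from scalar curvature geometry. There one adds a potential to a Dirac operator in order to bound the width of bands and cubes, and the tangent function appears as the extremal profile (see Gromov~\cite{Gromov}, Zeidler~\cite{Zeidler}, and Wang, Xie and Yu~\cite{WXY}). For us the identity $D_a^2=I$ plays the role of positive curvature.

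\section{Proof of auxiliary results}

\subsection{Proof of Lemma \ref{Comm}}

\begin{proof}
For real $t$ put $M(t)=e^{-\iu tg}Me^{\iu tg}$. Its entries are $M_{xy}e^{\iu t(g(y)-g(x))}$, and its derivative is $\iu e^{-\iu tg}[M,g]e^{\iu tg}$. Since $e^{\iu tg}$ is unitary,
$$
\|M(t)\|=\|M\|,\qquad\|M(t)-M(t')\|\leq|t-t'|\,\|[M,g]\|.
$$
The first part now follows from the identities
$$
M^g=\frac{M(1)-M(-1)}{2\iu},\qquad[M,e^{\pm\iu g}]=e^{\pm\iu g}\big(M(\pm1)-M(0)\big),\qquad\sin g=\frac{e^{\iu g}-e^{-\iu g}}{2\iu}.
$$

For the second part we may assume $\lambda>0$. Put $M=\sum_{j\in J}a_j\Gamma_j$, so that $\|M\|^2=\sum_{j\in J}a_j^2$. The function $g$ commutes with $\Gamma_j$ for $j\notin J$, hence $[D_a,g]=[M,g]$. The entries of this matrix are $M_{xy}(g(y)-g(x))$, and $|g(y)-g(x)|\leq\lambda$ whenever $M_{xy}\neq0$. The Fourier series of the triangle wave gives, for $|u|\leq\lambda$,
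$$
u=\sum_{l=0}^\infty b_l\sin(t_lu),\qquad\text{where}\quad b_l=\frac{8\lambda}{\pi^2}\,\frac{(-1)^l}{(2l+1)^2},\quad t_l=\frac{(2l+1)\pi}{2\lambda}.
$$
Therefore $[M,g]=\sum_lb_lM^{t_lg}$. Since $\sum_l|b_l|=\lambda$, the first part gives $\|[M,g]\|\leq\lambda\|M\|$.

For the third part let $Z_j$ be the function $x\mapsto x_j$. It anticommutes with $\Gamma_j$ and commutes with every other $\Gamma_l$. Thus
$$
[D_a,g]=2\sum_ja_jc_j\,\Gamma_jZ_j.
$$
The matrices $\Gamma_jZ_j$ anticommute pairwise and square to $-I$. So $[D_a,g]$ is a real antisymmetric matrix whose square is $-4\sum_ja_j^2c_j^2\cdot I$, and the claim follows.
\end{proof}

\subsection{Proof of Lemma \ref{Winding}}

\begin{proof}
Let $L$ be admissible and put $\alpha=L^{-1}dL$. Both $L^{-1}$ and $dL$ anticommute with $\Omega$, so $\alpha$ commutes with $\Omega$. From $d(L^{-1})=-L^{-1}(dL)L^{-1}$ we get $d\alpha=-\alpha^2$. In particular $\alpha^2$ is closed, and since $n-1$ is odd, $d(\alpha^{n-1})=-\alpha^n$.

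In $\tr(\Omega\alpha^n)$, move the first factor $\alpha$ past $\Omega$ and then cyclically to the last position. It passes $n-1$ forms of degree one, so
$$
\tr(\Omega\alpha^n)=(-1)^{n-1}\tr(\Omega\alpha^n)=-\tr(\Omega\alpha^n).
$$
Hence $\tr(\Omega\alpha^n)=0$, and the form $\tr(\Omega\alpha^{n-1})$ is closed. Stokes' theorem on $S^{n-1}\times[0,1]$ proves the first part.

Now let $L=D\otimes\gamma$, where $D=D_a$. This map is admissible because $D^2=I$ on the sphere and $D$ anticommutes with $\omega$. We have $\alpha=(D\,dD)\otimes I_p$. Differentiating $D^2=I$ gives $D\,dD=-dD\,D$ on the sphere. Hence $(D\,dD)^2=-(dD)^2$ and
$$
\tr(\Omega\alpha^{n-1})=(-1)^{n/2-1}\,p\,\tr\left(\omega D(dD)^{n-1}\right).
$$
Let $\omega_j$ be the product $\Gamma_1\cdots\Gamma_n$ with $\Gamma_j$ omitted, and let $\sigma_j$ be the form $da_1\wedge\dots\wedge da_n$ with $da_j$ omitted. The matrices $\Gamma_j$ anticommute and so do the forms $da_j$. Therefore
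$$
(dD)^{n-1}=(n-1)!\sum_j\omega_j\sigma_j.
$$
If $l\neq j$, then $\omega\Gamma_l\omega_j=\pm\Gamma_j\Gamma_l$. This matrix has zero diagonal and thus zero trace. If $l=j$, then $\omega\Gamma_j\omega_j=(-1)^{j-1}\omega^2$, and $\omega^2=\pm I$. We obtain
$$
\tr\left(\omega D(dD)^{n-1}\right)=(n-1)!\,\tr(\omega^2)\sum_j(-1)^{j-1}a_j\sigma_j.
$$
The last sum is the volume form of $S^{n-1}$, and $\tr(\omega^2)=\pm2^n$. So $W(L)\neq0$.
\end{proof}

\subsection{Proof of Lemma \ref{Key}}

\begin{proof}
We will add to $D_a$ a potential built from the functions $\tan(\tau\theta_k)$ and let $\tau$ grow from $0$ towards $1$. Condition \eqref{hyp} keeps the sum invertible. If the conclusion of the lemma fails, the potential becomes large at every vertex. Then $D_a$ can be dropped, and the family is deformed to a constant one, against Lemma \ref{Winding}.

We turn to the details. The functions $a\mapsto\|[D_a,\theta_k]\|$ are continuous, the sphere is compact, and the finitely many inequalities \eqref{hyp} are strict. So there are smooth functions $w_1,\dots,w_m$ on $S^{n-1}$ such that
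\begin{equation}\label{weights}
w_k(a)>\|[D_a,\theta_k]\|\qquad\text{and}\qquad\sum_{k\colon x\in N(\theta_k)}w_k(a)^2<1
\end{equation}
for all $a$, $k$ and $x$. In particular, all $w_k$ are bounded below by some $w_{\min}>0$.

Let $\gamma_0,\dots,\gamma_m$ be real symmetric $p\times p$ matrices that anticommute pairwise and square to $I_p$. For example, take the matrices $\Gamma_j$ of the cube $Q_{m+1}$. For $a\in S^{n-1}$ and $\tau\in[0,1)$ put
$$
T_k=\tan(\tau\theta_k),\qquad U(a,\tau)=\sum_{k=1}^mw_k(a)\,T_k\otimes\gamma_k,\qquad L(a,\tau)=D_a\otimes\gamma_0+U(a,\tau).
$$
The functions $T_k$ are odd and $n$ is even. So every summand here is a real symmetric matrix that anticommutes with $\Omega$.

We claim that $L=L(a,\tau)$ is invertible. Write $w_k=w_k(a)$ and $U=U(a,\tau)$. The matrices $T_k$ commute with each other, the matrices $\gamma_k$ anticommute, and $D_a^2=I$. Therefore
\begin{equation}\label{square}
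U^2=\sum_kw_k^2\,T_k^2\otimes I_p,\qquad L^2=I+U^2+\sum_kw_k\,[D_a,T_k]\otimes\gamma_0\gamma_k.
\end{equation}
Put $C_k=1/\cos(\tau\theta_k)$ and $B_k=(D_a)^{\tau\theta_k}$, in the notation of Lemma \ref{Comm}. The identity
$$
\tan u-\tan v=\frac{\sin(u-v)}{\cos u\cos v},
$$
applied to each entry, shows that $[D_a,T_k]=C_kB_kC_k$. By the first part of Lemma \ref{Comm} and by \eqref{weights},
$$
\|B_k\|\leq\tau\|[D_a,\theta_k]\|\leq w_k.
$$

Let $P_k$ be the indicator function of $N(\theta_k)$. An entry $(B_k)_{xy}$ can be nonzero only if $\dist(x,y)=1$ and $\theta_k(x)\neq\theta_k(y)$. In that case both $x$ and $y$ lie in $N(\theta_k)$. Thus $B_k=P_kB_kP_k$. Also $(P_kC_k)^2=P_k(I+T_k^2)=P_k+T_k^2$. Since $\gamma_0\gamma_k$ is unitary, every vector $\xi$ satisfies
$$
\big|\big\langle\xi,([D_a,T_k]\otimes\gamma_0\gamma_k)\xi\big\rangle\big|\leq w_k\big\|(P_kC_k\otimes I_p)\xi\big\|^2=w_k\big\langle\xi,((P_k+T_k^2)\otimes I_p)\xi\big\rangle.
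$$
We substitute this into \eqref{square}. The terms containing $T_k^2$ cancel against $U^2$, and we are left with
$$
\|L\xi\|^2=\langle\xi,L^2\xi\rangle\geq\Big\langle\xi,\Big(\Big(I-\sum_kw_k^2P_k\Big)\otimes I_p\Big)\xi\Big\rangle.
$$
By \eqref{weights} the diagonal matrix $I-\sum_kw_k^2P_k$ has positive diagonal entries. So $L\xi\neq0$ for $\xi\neq0$, which proves the claim.

Thus $L$ is admissible on $S^{n-1}\times[0,1)$, and $L(a,0)=D_a\otimes\gamma_0$. Lemma \ref{Winding} gives
\begin{equation}\label{nonzero}
W(L(\cdot,\tau))\neq0\qquad\text{for all }\tau\in[0,1).
\end{equation}

Suppose now that for every $x\in Q_n$ there is $k$ with $|\theta_k(x)|=\pi/2$. Fix $\tau<1$ such that $w_{\min}\tan(\tau\pi/2)>1$. By \eqref{square}, the matrix $U(a,\tau)^2$ is diagonal and all its diagonal entries exceed $1$. So $\|U(a,\tau)\xi\|>\|\xi\|$ for $\xi\neq0$, whereas $\|D_a\otimes\gamma_0\|=1$. It follows that
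$$
(1-\mu)\,D_a\otimes\gamma_0+U(a,\tau),\qquad\mu\in[0,1],
$$
is an admissible homotopy from $L(\cdot,\tau)$ to $U(\cdot,\tau)$. Next consider
$$
\sum_k\big((1-\mu)w_k(a)+\mu\big)\,T_k\otimes\gamma_k,\qquad\mu\in[0,1].
$$
All the coefficients are positive, and at each vertex some $T_k$ is nonzero. As in \eqref{square}, the square of this matrix is diagonal with positive diagonal entries. So this is an admissible homotopy from $U(\cdot,\tau)$ to a map that does not depend on $a$. By Lemma \ref{Winding} we get $W(L(\cdot,\tau))=0$, which contradicts \eqref{nonzero}.
\end{proof}

\section{Lower bounds}

\subsection{Proof of Theorem \ref{MainCube}}

\begin{proof}
Deleting the last coordinate is a homomorphism from $Q(n+1,s)$ to $Q(n,s)$. So both statements for $Q(n,s)$ follow from the same statements for $Q(n+1,s)$, and we may assume that $n$ is even.

Let $A_1,\dots,A_m$ be the nonempty classes of a proper coloring of $Q(n,s)$. The number of coordinates in which $x$ and $y$ agree is $\dist(x,-y)$. Hence
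\begin{equation}\label{separated}
\dist(A_k,-A_k)\geq s+1\qquad\text{for all }k.
\end{equation}
Put $\rho=(s+1)/2$, write $u_+=\max\{u,0\}$, and define
$$
\theta_k(x)=\frac{\pi}{2\rho}\Big(\big(\rho-\dist(x,A_k)\big)_+-\big(\rho-\dist(x,-A_k)\big)_+\Big).
$$
This function is odd. By \eqref{separated}, at most one of the two terms is nonzero at any vertex. So $|\theta_k|\leq\pi/2$ everywhere and $\theta_k=\pi/2$ on $A_k$.

Let us check that $\theta_k$ is $\frac{\pi}{2\rho}$-Lipschitz. Let $\dist(x,y)=1$. If $\theta_k(x)\theta_k(y)\geq0$, then one of the two terms vanishes at both $x$ and $y$, and the other one is $1$-Lipschitz. If $\theta_k(x)>0>\theta_k(y)$, then
$$
\theta_k(x)-\theta_k(y)=\frac{\pi}{2\rho}\big(2\rho-\dist(x,A_k)-\dist(y,-A_k)\big)\leq\frac{\pi}{2\rho},
$$
because $\dist(x,A_k)+1+\dist(y,-A_k)\geq2\rho$ by \eqref{separated}. The second part of Lemma \ref{Comm} now gives
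$$
\|[D_a,\theta_k]\|\leq\frac{\pi}{s+1}\qquad\text{for all }a\in S^{n-1}.
$$

Every vertex belongs to some class, so the conclusion of Lemma \ref{Key} is false. Therefore \eqref{hyp} fails, and some vertex $x$ lies in $N(\theta_k)$ for at least $(s+1)^2/\pi^2$ values of $k$. In particular, $m\geq(s+1)^2/\pi^2$.

Consider one of these values of $k$. The function $\theta_k$ is nonzero only at distance less than $\rho\leq s$ from $A_k\cup(-A_k)$. So $A_k$ contains a vertex at distance at most $s$ from $x$ or from $-x$. Such a vertex is a neighbor of $-x$ or of $x$ in $Q(n,s)$. Hence one of these two vertices has neighbors of at least $(s+1)^2/(2\pi^2)$ colors.

Finally, let $n\geq2r$ and $r>s$. Identify $[r]\times\{-1,1\}$ with a subset of $[n]$, and to each $z\in Q_r$ assign the $r$-element set $\{(j,z_j):j\in[r]\}$. The intersection of two such sets has one element for each coordinate in which the two vectors agree. Thus $Q(r,s)$ is a subgraph of $G(n,r,\leq s)$, and both statements carry over.
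\end{proof}

\subsection{Proof of Theorem \ref{MainExact}}

\begin{proof}
We reserve a small part of the ground set and use it to raise intersections to size exactly $s$. Choose $\eta\in(0,1/4)$ with $(1-4\eta)^2/\pi^2\geq1/\pi^2-\varepsilon$, and take $\delta$ from Theorem \ref{FranklRodl}. Put $h=\lfloor(1-4\eta)s\rfloor$ and $q=r-2s\geq0$. Let $s$ be large in terms of $\eta$, so that in particular $h\geq1$. Consider a proper coloring of $G(n,r,s)$ with $m$ colors. We may assume that $m\leq s^2$.

Since $4s+2q=2r\leq n$, we can find in $[n]$ a set $R$ of size $4s$ and a copy of $[q]\times\{-1,1\}$ disjoint from it. For $z\in Q_q$ and a $2s$-element set $F\subset R$ put
$$
A(z,F)=F\cup\{(j,z_j):j\in[q]\}.
$$
This is a vertex of $G(n,r,s)$. Let $c(z)$ be a color that occurs most often among the vertices $A(z,F)$ with a given $z$. Let $\cF_z$ be the family of all $F$ for which $A(z,F)$ has this color. Then
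$$
|\cF_z|\geq\frac1{s^2}\binom{4s}{2s}\geq\frac{2^{4s}}{s^2(4s+1)},
$$
so for large $s$ we have $|\cF_z||\cF_{z'}|>(4-\delta)^{4s}$ for all $z$ and $z'$.

Suppose that $z$ and $z'$, not necessarily distinct, agree in exactly $u\leq h$ coordinates. The number $\ell=s-u$ satisfies
$$
\eta\cdot4s\leq\ell\leq s\leq(1/2-\eta)\cdot4s.
$$
By Theorem \ref{FranklRodl} there are $F\in\cF_z$ and $F'\in\cF_{z'}$ with $|F\cap F'|=\ell$. Then $|A(z,F)\cap A(z',F')|=\ell+u=s$. These two vertices are adjacent, and so $c(z)\neq c(z')$.

The case $z=z'$ shows that $q>h$. It follows that $c$ is a proper coloring of $Q(q,h)$. By Theorem \ref{MainCube},
$$
m\geq\frac{(h+1)^2}{\pi^2}\geq\frac{(1-4\eta)^2s^2}{\pi^2}\geq\left(\frac1{\pi^2}-\varepsilon\right)s^2.\qedhere
$$
\end{proof}

\section{Upper bounds}

\subsection{Proof of Theorem \ref{Nonlinear}}

\begin{proof}
It is enough to prove the second statement, since $d=m$ is always allowed. After adding a coordinate on which no function depends, if necessary, we may assume that $n$ is even. Fix $S>\frac{\pi}{2}\sqrt d$ and put
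$$
\theta_k=\frac{\pi}{2S}\max\{-S,\min\{S,f_k\}\}.
$$
Let $J_k$ be the set of coordinates on which $f_k$ depends. The function $\theta_k$ is odd, takes values in $[-\pi/2,\pi/2]$, is $\frac{\pi}{2S}$-Lipschitz, and depends only on the coordinates in $J_k$. By the second part of Lemma \ref{Comm}, for every $a\in S^{n-1}$
$$
\sum_k\|[D_a,\theta_k]\|^2\leq\frac{\pi^2}{4S^2}\sum_k\sum_{j\in J_k}a_j^2\leq\frac{\pi^2d}{4S^2}<1.
$$
Lemma \ref{Key} gives a vertex $x$ with $|f_k(x)|<S$ for all $k$. The cube is finite, so we can let $S$ decrease to $\frac{\pi}{2}\sqrt d$.
\end{proof}

\subsection{Proof of Theorem \ref{Komlos}}

\begin{proof}
After adding a zero vector, if necessary, we may assume that $n$ is even. Let $v_{jk}$ be the $k$-th coordinate of $v_j$, and put $f_k(x)=\sum_jv_{jk}x_j$. Fix $S>2\pi$. This time we need a smoother truncation, namely
$$
\varphi(u)=\frac{\pi}{S}\int_0^u\left(1-\frac{|y|}{S}\right)_+dy.
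$$
The function $\varphi$ is odd, $|\varphi|\leq\pi/2$, and $|\varphi(u)|<\pi/2$ if and only if $|u|<S$.

The integrand equals $\int\cos(ty)\,\nu(dt)$, where $\nu$ is the probability measure on $\R$ with the Fej\'er density $\frac{1-\cos St}{\pi St^2}$. Hence
$$
\varphi(u)=\frac{\pi}{S}\int\frac{\sin tu}{t}\,\nu(dt).
$$
Put $\theta_k=\varphi(f_k)$. The first part of Lemma \ref{Comm} gives $\|[D_a,\sin(tf_k)]\|\leq|t|\,\|[D_a,f_k]\|$. Integrating, we get $\|[D_a,\theta_k]\|\leq\frac{\pi}{S}\|[D_a,f_k]\|$. By the third part of the same lemma, for every $a\in S^{n-1}$
$$
\sum_k\|[D_a,\theta_k]\|^2\leq\frac{4\pi^2}{S^2}\sum_ja_j^2\sum_kv_{jk}^2\leq\frac{4\pi^2}{S^2}<1.
$$
Lemma \ref{Key} gives a vertex $x$ with $|f_k(x)|<S$ for all $k$. Now let $S$ decrease to $2\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{Hadamard} and Corollary \ref{Order}}

\begin{proof}
Put $h=n-2r+2s$, and note that $h<n$. Represent each subset of $[n]$ by its vector of signs. The vectors of two $r$-element sets $A$ and $B$ agree in $n-2r+2|A\cap B|$ coordinates. Hence $G(n,r,\leq s)$ is a subgraph of $Q(n,h)$.

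For every $u\in[-1,1]^n$, the set $I_u=\{x\in Q_n:\langle u,x\rangle>h\}$ is independent in $Q(n,h)$. Indeed, for $x,y\in I_u$ we have $\langle u,x+y\rangle>2h$. So $x+y$ has more than $h$ nonzero coordinates, that is, $x$ and $y$ agree in more than $h$ coordinates.

We first recall the coloring from \cite{BCK}. Suppose that $2h^2\leq n$, and take a power of two $q$ with $h^2<q\leq2h^2$. Let $u_1,\dots,u_q$ be the rows of a Hadamard matrix of order $q$, extended by zeros to length $n$. Every $x\in Q_n$ satisfies $\sum_k\langle u_k,x\rangle^2=q^2$, so $|\langle u_k,x\rangle|\geq\sqrt q>h$ for some $k$. Thus the $2q\leq4h^2$ sets $I_{\pm u_k}$ cover $Q_n$. This proves Theorem \ref{Hadamard}.

Now assume the hypotheses of Corollary \ref{Order}. Then $h\leq(C+2)s\leq C(C+2)\sqrt n$. If $u$ is a uniformly random vertex of $Q_n$, then each $x$ belongs to $I_u$ with the same probability. This probability is at least a positive constant depending only on $C$. For large $n$ this follows from the central limit theorem, and for the remaining $n$ from the inequality $h<n$. So $\chi_f(Q(n,h))=O(1)$, and Theorem \ref{General} gives
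\begin{equation}\label{listupper}
\chi_L(G(n,r,\leq s))\leq\chi_L(Q(n,h))=O(n).
\end{equation}
If $2h^2>n$, the right-hand side is $O(s^2)$. If $2h^2\leq n$, Theorem \ref{Hadamard} applies. In both cases $\chi(G(n,r,\leq s))=O(s^2)$.

On the other hand, Theorem \ref{MainExact} gives $\chi(G(n,r,s))=\Omega(s^2)$, the case of bounded $s$ being trivial. As $G(n,r,s)$ is a subgraph of $G(n,r,\leq s)$, both graphs have chromatic number $\Theta(s^2)$. If $s\geq\sqrt n/C$, then this lower bound is $\Omega(n)$, and \eqref{listupper} shows that both list chromatic numbers are $\Theta(n)$.
\end{proof}

\end{document}
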